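\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{nthm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hdim}{\dim_{\mathrm H}}
\newcommand{\pdim}{\dim_{\mathrm P}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\tube}{\mathbf{T}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\begin{abstract}
We construct norms on $\R^d$, $d\ge2$, for which the pinned Falconer problem has the best possible answer for all Borel sets at once. A set of Hausdorff dimension $s\le1$ has pinned distance sets of dimension arbitrarily close to $s$, and a set of dimension greater than $1$ has a pinned distance set of positive length. In particular, the planar pinned Falconer conjecture holds for these norms. Above dimension $4$, whatever the value of $d$, some pinned distance set contains an interval. The norms are random, positively curved, and as close as desired in $C^2$ to the Euclidean norm.
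\end{abstract}

\title[Pinned distance sets for random norms]{On pinned distance sets \\ with respect to random $C^2$ norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent Fix a norm $\|\cdot\|_*$ on $\R^d$, $d\ge2$. To a set $E\subseteq\R^d$ and a point $x\in\R^d$ one attaches the \textit{pinned distance set} and the \textit{distance set}
\[
\Delta_x^*(E):=\{\|x-y\|_*:y\in E\},\qquad \Delta^*(E):=\bigcup_{x\in E}\Delta_x^*(E).
\]
Falconer's problem asks how the Hausdorff dimension $\hdim E$ controls their size. For the Euclidean norm, lattice examples \cite{Fal} show that no threshold below $d/2$ forces positive length. A recent preprint of OpenAI \cite{OAI} proves that $\hdim E>d/2$ suffices for $\Delta^*(E)$ (see also \cite{BIY,ILL}), and Wang \cite{Wang} extends this to smooth positively curved norms.

Those arguments move both endpoints and do not produce a pin. The \textit{pinned Falconer conjecture} asks for a point $x\in E$ such that $\Delta_x^*(E)$ has positive length whenever $\hdim E>d/2$. For smooth positively curved norms, such a point is known to exist above $5/4$ in the plane \cite{GIOW} and above $\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$ \cite{DORZ}. In the Euclidean plane, Liu \cite{Liu} reaches the threshold $1$ when the set of pins has equal Hausdorff and packing dimensions. For general planar sets of dimension just above $1$, even full dimension of a pinned distance set is unknown \cite{Stull,IY}. We know of no planar norm for which the pinned conjecture has been proved.

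Our starting point is the work of Altaf, Bushling and Wilson on general norms. Here $\pdim$ is packing dimension.

\begin{nthm}[\cite{ABW1,ABW2}]
For every norm, set $E$ and point $x$,
\[
\hdim\Delta_x^*(E)\ge\hdim E-(d-1),
\]
and this cannot be improved for polyhedral norms. If the norm is $C^1$ or polyhedral, then $\sup_{x\in E}\pdim\Delta_x^*(E)\ge\frac1d\pdim E$.
\end{nthm}

This theorem and the examples of \cite{BDN} describe how badly a norm can behave. We determine how well one can behave.

\subsection{Main results}
Call a norm \textit{curved} if it is $C^2$ away from the origin and its Hessian at each $z\ne0$ is positive definite on $z^\perp$.

\begin{thm}\label{thm:main}
Let $d\ge2$. Every $C^2(S^{d-1})$-neighborhood of a curved norm on $\R^d$ contains a curved norm $\|\cdot\|_*$ such that the following hold for every nonempty Borel set $E\subseteq\R^d$.
\begin{enumerate}
\item[(a)] If $\hdim E\le1$, then for every $\eps>0$ there is $x\in E$ with
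\[
\hdim\Delta_x^*(E)\ge\hdim E-\eps.
\]
\item[(b)] If $\hdim E>1$, then $\Delta_x^*(E)$ has positive length for all $x\in\R^d$ outside a set of Hausdorff dimension at most $1$, and so for some $x\in E$.
\end{enumerate}
\end{thm}

No norm can do better. If $E$ lies on a line and $x\in E$, then $\Delta_x^*(E)$ has the same dimension as $E$, and it is null if $E$ has zero length. For $d=2$, part (b) proves the pinned Falconer conjecture for $\|\cdot\|_*$. For $d\ge3$ it replaces $d/2$ by $1$, which is impossible for the Euclidean norm.

The same norm has a dimension-free threshold for intervals. The classical Euclidean thresholds are $\frac{d+1}2$ for $\Delta^*(E)$ \cite{MS} and $\frac{d+2}2$ for pinned distance sets \cite{PS}.

\begin{thm}\label{thm:interval}
The norm in Theorem \ref{thm:main} can be chosen so that every Borel set $E$ with $\hdim E>4$ has a point $x$ for which $\Delta_x^*(E)$ contains an interval.
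\end{thm}

The norm is a random perturbation of the given one, and both theorems hold almost surely. The order of quantifiers matters. Earlier results on random metrics \cite{HI,AI} fix the set and then average over norms, whereas here the set may depend on the norm. In this respect the closest work is that of Matou\v sek \cite{Mat} and Alon, Buci\'c and Sauermann \cite{ABS} on finite sets in Baire-typical norms. From them we borrow the principle that a typical norm admits no configuration with many more coincidences than points. Their coincidences are exact, while ours hold only to precision $\delta$, so the available randomness is limited.

At precision $\delta$, a curved unit sphere can be perturbed independently on caps of radius $\delta^{1/2}$, and a set of dimension $s\le1$ sees about $\delta^{-s/2}$ of them. This is too little randomness for a union bound over sets of $\delta^{-s}$ points. However, if each pin saw only $\delta^{-\tau}$ distances, then a random sample of slightly more than $\delta^{-\tau/2}$ points would contain many more isosceles triples than points. For $\tau<s$, a union bound over such samples succeeds. Positive length corresponds to the critical case $\tau=1$, where we gain room by confining the points $y$ to a small cube. The use of samples is a form of Maurey's empirical method \cite{Pis}, and the removal of heavy tubes follows \cite{GIOW}.

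\subsection{Outline}
Section \ref{s:prelim} collects facts about tubes, Frostman measures and sampling. In \S\ref{s:norm} we build the norm and isolate the one almost sure event on which everything rests. Isosceles triples with a short base are treated in \S\ref{s:short}, and the others in \S\ref{s:count}. Theorem \ref{thm:main} is proved in \S\ref{s:low} and \S\ref{s:high}, and Theorem \ref{thm:interval} in \S\ref{s:interval}.

\section{Preliminaries}\label{s:prelim}

\noindent We write $|\cdot|$ for the Euclidean norm. An \textit{$s$-Frostman measure} is a compactly supported probability measure with $\mu(B(x,r))\lesssim r^s$. A Borel set carries one for every $0<s<\hdim E$. For this and the other standard facts on energies and projections, see \cite{Mattila}.

A pair $(\nu,\mu)$ is in \textit{standard position} if $\spt\nu\subset B(0,\frac14)$ and $\spt\mu\subset B(y_0,\frac14)$ for some $|y_0|=2$. Any two Frostman measures can be put in this position by restricting to small balls, normalizing, translating and dilating. The last two operations only rescale distances. Let $\tube_r(x,y)$ be the $10r$-neighborhood of the line through $x$ and $y$.

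We quote two results about $t$-Frostman measures $\nu,\mu$ in the plane with disjoint supports.
\begin{enumerate}
\item[(R1)] (Orponen \cite{Orp}; see \cite[Theorem 3.7]{GIOW}.) If $t>1$, there is $p>1$ with $\int\|\pi^y\nu\|_{L^p(S^1)}^p\,d\mu(y)<\infty$, where $\pi^y$ is radial projection from $y$.
\item[(R2)] (Orponen, Shmerkin and Wang \cite[Corollary 2.22]{OSW}.) If $t'<t\le1$ and both measures vanish on lines, there is a Borel set $G$ with $(\nu\times\mu)(G)\ge\frac23$ such that $\nu\{x\in T:(x,y)\in G\}\lesssim r^{t'}$ for every $y$ and every tube $T\ni y$ of width $r$.
\end{enumerate}

\begin{lem}\label{lem:tubes}
Let $0<s<2$ and $0<\beta'<\min(s,1)$. Let $\nu,\mu$ be $s$-Frostman measures on $\R^d$ in standard position that vanish on lines. After replacing them by normalized restrictions to compact sets, there are $\kappa>0$ and a Borel set $G$ with $(\nu\times\mu)(G)>0$ such that
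\[
(\nu\times\mu)\big\{(x,y)\in G:(\nu+\mu)(\tube_{2r}(x,y))>r^{\beta'}\big\}\lesssim r^\kappa\qquad(0<r<1).
\]
If $s>1$, one can take $G=\R^d\times\R^d$.
\end{lem}

\begin{proof}
Fix $t\in(\beta',s)$, with $t>1$ if $s>1$. A positive-measure set of orthogonal projections onto $2$-planes separates the two supports. For almost every projection both images have finite $t$-energy. For almost every projection they also vanish on lines, by Fubini's theorem, since almost every triple of points is noncollinear. Fix such a projection, and restrict to compact sets on which the $t$-potentials of the images are bounded. The images are then $t$-Frostman. Tubes project into tubes, so it suffices to argue in the plane.

For fixed $y\in\spt\mu$, the points $x\in\spt\nu$ with $\nu(\tube_{2r}(x,y))>\frac12r^{\beta'}$ lie in $O(r^{-\beta'})$ tubes of width $O(r)$ through $y$. If $s>1$, H\"older's inequality bounds their measure by $O(\|\pi^y\nu\|_p\,r^{(1-\beta')(1-1/p)})$, and we integrate using (R1). If $s\le1$, (R2) with $\beta'<t'<t$ bounds the measure of those with $(x,y)\in G$ by $O(r^{t'-\beta'})$. Repeat with $\nu$ and $\mu$ exchanged, and intersect the two sets $G$.
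\end{proof}

The next lemma is a standard decomposition into rescaled Frostman measures.

\begin{lem}\label{lem:pieces}
Let $\mu$ be $s$-Frostman on $B(0,3)$, let $0<s_1<s$, and let $\varrho<1$ be dyadic. Then $\mu$ is a finite sum $\sum_iw_i\mu_i$ plus a positive measure of mass $O(\varrho)$. Each $\mu_i$ is a probability measure carried by a dyadic cube of side $\rho_i$, and
\[
\varrho^{(d+1)/(s-s_1)}\lesssim\rho_i\le\varrho,\qquad \mu_i(B(y,\ell))\lesssim(\ell/\rho_i)^{s_1}\quad\text{for all }y,\ell.
\]
\end{lem}

\begin{proof}
Let $\tilde\mu$ be the part of $\mu$ not yet removed. Suppose some dyadic cube of side $\varrho$ has $\tilde\mu$-mass at least $\varrho^{d+1}$. Choose a dyadic subcube $Q$, of side $\rho$, maximizing $\tilde\mu(Q)\rho^{-s_1}$. Then $\varrho^{d+1}\le\tilde\mu(Q)\rho^{-s_1}\lesssim\rho^{s-s_1}$, and maximality gives the ball condition for the normalization of $\tilde\mu|_Q$. Remove this piece and repeat. The removed masses are bounded below, so the process stops, and it leaves mass $O(\varrho^{-d}\varrho^{d+1})$.
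\end{proof}

Finally, let $(h_v)$ be a finite family of nonnegative bounded functions on a product of $j$ probability spaces. Draw $M$ independent points from each factor, and let $U_v$ be the average of $h_v$ over the resulting $M^j$ tuples. Put
\[
a_v:=\E U_v=\E h_v,\qquad V:=\sum_v\Var U_v.
\]

\begin{lem}\label{lem:sample}
With $R$ running over the nonempty sets of coordinates, and for every $T>0$,
\begin{align}
V&\le\sum_RM^{-|R|}\sum_v\E\big[\E(h_v\mid R)^2\big],\label{eq:var}\\
\sum_v\min(a_v,T)&\le4\,\E\sum_v\min(U_v,T)+16V/T.\label{eq:min}
\end{align}
\end{lem}

\begin{proof}
Two tuples that share exactly the coordinates in $R$ contribute covariance at most $\E[\E(h_v\mid R)^2]$. The proportion of such pairs is at most $M^{-|R|}$, which gives \eqref{eq:var}. If $a_v\le T/2$, then $(U_v-T)_+\le(U_v-a_v)^2/2T$, so $a_v\le\E\min(U_v,T)+\Var U_v/2T$. If $a_v>T/2$, Chebyshev's inequality gives $\E\min(U_v,T)\ge\frac T4(1-16\Var U_v/T^2)$.
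\end{proof}

\section{Construction of the norm}\label{s:norm}

\noindent Let $\sd(z,z')$ be the sine of the angle between the lines spanned by $z$ and $z'$. This is a metric on lines through the origin. Throughout, the \textit{level} $n$ and the \textit{scale} $r$ are related by $r=2^{-n}$. Let $\V_n$ be a maximal $r/100$-separated set of lines, and let $v(z)\in\V_n$ be a line nearest to $z$, with ties broken by a fixed rule. The \textit{cap} of $v\in\V_n$ is $\{z:\sd(z,v)<r\}$. The caps of one level have bounded overlap.

Fix a smooth $\psi:[0,\infty)\to[0,1]$ with $\psi(t)=1-t$ for $t\le\frac12$ and $\psi(t)=0$ for $t\ge1$. Let $\xi_{n,v}$ be independent random variables with density $\chi(t):=(1-|t|)_+$. Given a curved norm $N_0$ and a large integer $n_0$, define
\[
g_n(z):=\frac{r^2}{n^2}\sum_{v\in\V_n}\xi_{n,v}\,|z|\,\psi\Big(\frac{\sd(z,v)^2}{r^2}\Big),\qquad N:=N_0+\sum_{n\ge n_0}g_n,
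\]
and put $N_n:=N-g_n$ for $n\ge n_0$. Each $g_n$ is even and $1$-homogeneous, and $|D^jg_n(z)|\lesssim n^{-2}r^{2-j}$ for $j\le2$ and $1\le|z|\le3$. So if $n_0$ is large, every realization $\|\cdot\|_*:=N$ is a curved norm in the prescribed neighborhood of $N_0$, and
\begin{equation}\label{eq:amp}
|g_n(z)|\le r^2/8,\qquad|\nabla g_n(z)|\le r/8\qquad(1\le|z|\le3).
\end{equation}

\begin{lem}\label{lem:coef}
Let $1\le|z|\le3$ and $n\ge n_0$, with $n_0$ large.
\begin{enumerate}
\item[(a)] The coefficient of $\xi_{n,v(z)}$ in $N(z)$ is $\gtrsim r^2/n^2$. This variable does not affect $N(z')$ if $\sd(z,z')>2r$.
\item[(b)] Let $|e|=1$ and $|\nabla N_n(z)\cdot e|\le r/2$. There is $v(z,e)\in\V_n$, depending only on $z$, $e$ and $n$, whose cap contains $z$ and whose variable has coefficient $\gtrsim r/n^2$ in $\nabla N(z)\cdot e$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is immediate. For (b) we may take $|z|=1$. Let $e^\perp$ be the component of $e$ orthogonal to $z$. Since $\nabla N_n(z)\cdot z=N_n(z)\gtrsim1$ and $\nabla N_n$ is bounded, $|e^\perp|\gtrsim1$. Put $h_0:=re^\perp/2|e^\perp|$ and $v:=v(z+h_0)$. This line is spanned by $z+h$ with $h\perp z$ and $|h-h_0|\le r/50$. Near $z$ its bump equals $|z|(1-\sd(z,v)^2/r^2)$, whose derivative along $e$ is
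\[
\frac{2\,e^\perp\cdot h}{r^2(1+|h|^2)}+O(1)\gtrsim\frac1r.\qedhere
\]
\end{proof}

We need a one-sided concentration inequality.

\begin{lem}\label{lem:tail}
Let $F_i$, $i\in I$, be finitely many $[0,1]$-valued functions of independent variables $\xi_v$. Suppose $F_i$ depends only on a set $\V(i)$ of at most $C_1$ variables. Suppose also that, for a designated $v_i\in\V(i)$, the average of $F_i$ over $\xi_{v_i}$ alone never exceeds $q$. Put $S_v:=\sum_{v_i=v}F_i$. For $T,D>0$, with probability at least $1-e^{-D}$,
\[
\sum_v\min(S_v,T)\le2^{C_1}(2q|I|+DT).
\]
\end{lem}

\begin{proof}
For a set $J$ of variables, let $S_v^J$ be the sum of those $F_i$ with $v_i=v$ and $\V(i)\cap J=\{v\}$. Put $Y_v^J:=\min(S_v^J,T)/T$. Given the variables outside $J$, the $Y_v^J$ are independent, lie in $[0,1]$, and have total mean at most $q|I|/T$. Since $e^y\le1+2y$ on $[0,1]$,
\[
\E\exp\sum_vY_v^J\le e^{2q|I|/T}.
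\]
Average over all $J$. The average of $Y_v^J$ is at least $2^{-C_1}\min(S_v,T)/T$, because $TY_v^J\ge(S_v^J/S_v)\min(S_v,T)$. Jensen's and Markov's inequalities finish the proof.
\end{proof}

We now list the finite configurations to which a union bound will be applied. Let $m$ be a large integer and put
\[
\delta:=4^{-m},\qquad\Lambda:=\delta^3\Z^d\cap B(0,3).
\]
Only levels $n_0\le n\le m$ occur, so $r\ge\delta^{1/2}$. Lists may have repeated entries.

A \textit{filter} is specified by a list $P_n$ of points of $\Lambda$ and a list $B_n$ of elements of $\V_n$ for each level. It is the set $\Gamma$ of pairs $(x,y)\in\Lambda^2$ with $1\le|x-y|\le3$ such that, at each level,
\begin{itemize}
\item $\tube_r(x,y)$ contains at most $m^2$ entries of $P_n$, and
\item $x-y$ lies in the cap of no entry of $B_n$.
\end{itemize}

For points $x,y,y'$ we always write
\[
z:=x-y,\qquad z':=x-y',\qquad e:=(y'-y)/|y'-y|.
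\]
A triple $(x,y,y')$ is \textit{wide} at level $n$ if $\sd(z,z')>2r$. It is a \textit{candidate} if it is wide, $(x,y),(x,y')\in\Gamma$, and $|N_n(z)-N_n(z')|\le r^2/2$.

Put $k(u):=\chi(u)-\frac14\chi(u/4)$ and $K:=k*k$. These are bounded, have integral zero, and vanish outside $[-8,8]$. With $\chi_\delta:=\delta^{-1}\chi(\cdot/\delta)$ and $k_\delta:=\chi_\delta-\chi_{4\delta}$, every finite measure $f$ on $\R$ satisfies
\begin{equation}\label{eq:K}
\delta\|f*k_\delta\|_2^2=\iint K\Big(\frac{u-u'}\delta\Big)\,df(u)\,df(u').
\end{equation}

A \textit{test} of level $n$ is a family $(F_i)_{i\in I}$ of one of the following four types. It is built from a filter, some lists of points of $\Lambda$, and two numbers $t,T\in\{2^j:|j|\le m^2\}$. Tuples are formed by taking one entry from each list.
\begin{enumerate}
\item[(T1)] There is a list of points $x$ and a list of pairs $(y,y')$ with $y\ne y'$. The indices are the tuples with $(x,y)\in\Gamma$ and $|\nabla N_n(z)\cdot e|\le r/2$. We put $F_i:=\mathbf 1\{|\nabla N(z)\cdot e|\le t\}$, $v_i:=v(z,e)$ and $q:=t/r$.
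\item[(T2)] There are three lists, of points $x$, $y$ and $y'$. The indices are the candidates. We put $F_i:=\mathbf 1\{|N(z)-N(z')|\le t\}$, $v_i:=v(z)$ and $q:=t/r^2$.
\item[(T3)] There are two triples of lists, $W_0$ and $W$. Let $B$ be the set of $v$ such that more than $T$ candidates from $W_0$ have $v(z)=v$. The indices are the candidates from $W$ with $v(z),v(z')\notin B$. We put $F_i:=K((N(z)-N(z'))/\delta)$.
\item[(T4)] There is a list of points $x$, each carrying a sign and a number $u\in\delta^3\Z\cap[-m,m]$, and a list of points $y$. The indices are the tuples with $1\le|z|\le3$ and $|N_n(z)-u|\le r^2/2$. We put $F_i:=\pm k((N(z)-u)/\delta)$.
\end{enumerate}
The \textit{size} of a test is the total length of its lists, including those of the filter. In (T1) and (T2), let $S_v:=\sum_{v_i=v}F_i$. In (T3) and (T4), let $L_v$ be the number of indices with $v(z)=v$ or, in (T3), with $v(z')=v$.

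\begin{prop}\label{prop:event}
Almost surely, for all large $m$ and all $M\ge1$, every test of size at most $M$ satisfies
\begin{align}
\sum_v\min(S_v,T)&\lesssim m^2\big(q|I|+MT\big)&&\text{in (T1), (T2),}\label{eq:upper}\\
\Big|\sum_iF_i\Big|&\lesssim m^4\Big(\frac\delta{r^2}\Big)^2|I|+m\Big(M\sum_vL_v^2\Big)^{1/2}&&\text{in (T3), (T4).}\label{eq:cancel}
\end{align}
\end{prop}

\begin{proof}
Fix the data of a test and condition on all levels other than $n$. This determines $I$, the $v_i$ and the $L_v$. Each $F_i$ depends on $O(1)$ of the remaining variables. Put $D:=Mm^2$.

In (T1) and (T2), Lemma \ref{lem:coef} shows that the average of $F_i$ over its designated variable is $O(n^2q)$. By Lemma \ref{lem:tail}, \eqref{eq:upper} fails with probability at most $e^{-D}$.

In (T3) and (T4), integrate first in $\xi_{n,v(z)}$. Its density is Lipschitz and $k,K$ have integral zero, so $|\E F_i|\lesssim(n^2\delta/r^2)^2$. Changing $\xi_{n,w}$ changes $\sum F_i$ by $O(\sum_{\sd(v,w)\le2r}L_v)$. By the bounded differences inequality \cite{McD}, \eqref{eq:cancel} fails with probability at most $2e^{-D}$.

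There are $e^{O(Mm)}$ choices of data of size at most $M$, and $e^{O(Mm)-Mm^2}$ is summable over $M\ge1$ and large $m$. Apply the Borel--Cantelli lemma.
\end{proof}

\emph{From now on we fix a norm satisfying Proposition \ref{prop:event}.} All later probabilities refer to sampling points from measures. The measures, samples and filters may depend on the norm, since the proposition covers every test.

\section{Establishing transversality at short range}\label{s:short}

\noindent In this section and the next, $\nu,\mu,G,\kappa$ are as in Lemma \ref{lem:tubes}. We fix
\[
0<\sigma<\beta<\beta'<\min(s,1),\qquad0<\eps<\tfrac1{10},
\]
and then $\eta>0$, sufficiently small in terms of all the other parameters. The notation $A\lessapprox B$ means $A\le m^CB$ for large $m$, with $C$ depending only on the fixed data. It will be iterated only a bounded number of times.

Round each point to the lower corner of its dyadic cube of side $\delta^3$, and keep the names $\nu,\mu$ for the resulting measures on $\Lambda$. Call a pair in $\spt\nu\times\spt\mu$ \textit{light} if $(\nu+\mu)(\tube_r(x,y))\le r^{\beta'}$ for all dyadic $r\in[\delta^{1/2},\delta^\eps]$. By Lemma \ref{lem:tubes},
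\begin{equation}\label{eq:light}
\text{the pairs in $G$ whose rounding is not light have measure }O(\delta^{\kappa\eps}).
\end{equation}

For each such $r$, fix a list $P_n$ of $\lceil r^{-\beta}\rceil$ points with two properties. First, $\tube_r(x,y)$ contains at most $m^2$ entries whenever $(x,y)$ is light. Second, every $\tube_r(x,y)$ with $x,y\in\Lambda$ that contains at most $m^2$ entries has $(\nu+\mu)$-mass at most $20m^2r^\beta$. Independent samples from $\frac12(\nu+\mu)$ will do: by Chernoff's bounds each of the $e^{O(m)}$ requirements fails with probability at most $e^{-m^2}$.

A filter is \textit{admissible at scale $r$} if, at each dyadic scale $r'\in[r,\delta^\eps]$, it uses this list of points and a list of $\lessapprox(r')^{-\beta}$ caps, and it uses no other lists. By adding the fixed lists of points, we may regard it as admissible at any smaller scale. An intersection of $\lessapprox1$ admissible filters is admissible at the smallest of their scales.

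If $x-y$ and $x_0-y$ lie in one cap of scale $r$, then $x\in\tube_r(x_0,y)$. Hence a filter $\Gamma$ that is admissible at scale $r\le\delta^\eps$ has these properties.
\begin{enumerate}
\item[(A1)] Its lists have total length $\lessapprox r^{-\beta}$.
\item[(A2)] Given $y$ and a cap of scale $r$, the points $x$ with $(x,y)\in\Gamma$ and $x-y$ in that cap have $\nu$-measure $\lessapprox r^\beta$. The same holds with $(x,\nu)$ and $(y,\mu)$ exchanged.
\item[(A3)] Given $y$, the points $x$ for which $(x,y)$ is light but outside $\Gamma$ have $\nu$-measure $\lessapprox\delta^{\eps(\beta'-\beta)}$.
\end{enumerate}
For (A3), note that each cap of scale $r'$ accounts for measure at most $(r')^{\beta'}$.

At scale $r$, our random lists will have length
\[
M:=\lceil r^{-\beta}\rceil.
\]
We may delete the sample points that fall outside prescribed sets, while still normalizing counts by $M^j$. The next lemma passes from samples back to measures, at the cost of discarding a few caps.

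\begin{lem}\label{lem:prune}
Run a test of type (T1) or (T2) at scale $r$ on random lists, using a filter admissible at that scale and $\delta\le q\le1$. Let $h_v$ indicate that a tuple is an index with $F_i=1$ and $v_i=v$. Suppose that a random tuple is an index with probability $\lessapprox p$, where $\delta^{10}\le p\le\delta^{-10}$, and that $MV\lessapprox(qp)^2$. Then there is $B\subseteq\V_n$ with
\[
|B|\lessapprox M,\qquad\sum_{v\notin B}a_v\lessapprox qp.
\]
\end{lem}

\begin{proof}
By (A1), the test has size $\lessapprox M$. Divide \eqref{eq:upper} by $M^j$, take expectations, and apply \eqref{eq:min} with a normalized threshold $T\sim qp/M$. We obtain
\[
\sum_v\min(a_v,T)\lessapprox qp+MT+V/T\lessapprox qp.
\]
Take $B:=\{v:a_v>T\}$.
\end{proof}

\begin{lem}\label{lem:trans}
Let $\lambda$ be a measure on pairs $(y,y')$ of distinct points of $\Lambda$, with first marginal at most $\mu$. For each dyadic $t\ge\delta^{1/2}$ there is a filter $\Gamma$, admissible at scale $t$, such that
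\[
\Sigma_\Gamma(t):=(\nu\times\lambda)\big\{(x,y)\in\Gamma,\ |\nabla N(z)\cdot e|\le t\big\}\lessapprox\delta^{-\eps}t^\sigma.
\]
\end{lem}

\begin{proof}
This is trivial for $t\ge\delta^\eps/2$. Suppose it holds at a scale $r\le\delta^\eps$, and let $\delta^\eta r\le t\le r$. We prove it at scale $t$; every scale is reached in $O(1/\eta)$ such steps. By monotonicity we may assume $t\le r/4$.

Put $p:=\delta^{-\eps}r^\sigma$. Run (T1) on samples from $\nu$ and $\lambda$, completing $\lambda$ to a probability measure with a dummy point that is deleted when drawn. By \eqref{eq:amp}, each tuple counted by $\Sigma_\Gamma(t)$ is an index, and each index is counted by $\Sigma_\Gamma(r)\lessapprox p$. By (A2), both $\E(h_v\mid x)$ and $\E(h_v\mid y,y')$ are $\lessapprox r^\beta$. Thus \eqref{eq:var} gives
\[
MV\lessapprox pr^\beta\le\delta^{\eps(\beta-\sigma)}p^2\le\delta^{2\eta}p^2\le(qp)^2.
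\]
Add the caps from Lemma \ref{lem:prune} to the filter. Then $\Sigma_\Gamma(t)\lessapprox pt/r\le\delta^{-\eps}t^\sigma$.
\end{proof}

A \textit{collision at scale $r$ in $\Gamma$} is a triple in $\spt\nu\times\spt\mu\times\spt\mu$ with
\[
(x,y),(x,y')\in\Gamma,\qquad|N(z)-N(z')|\le r^2.
\]
If it is not wide, then $z/|z|$ and $z'/|z'|$ differ by $O(r)$, and by homogeneity so do $|z|$ and $|z'|$. Hence $|y-y'|\le C_0r$ for a constant $C_0$, which we take at least $\sqrt d$. Call a collision \textit{short} if $|y-y'|\le C_0r$.

\begin{prop}\label{prop:short}
Let $s_1\ge\sigma$. Suppose $\sum_iw_i\mu_i\le\mu$, where the $\mu_i$ are probability measures with $\mu_i(B(y,\ell))\lesssim(\ell/\rho_i)^{s_1}$ for $\ell\ge\delta$. The following holds for all $i$ outside a set of total weight $\lessapprox\delta^\eps$. For each dyadic $r\in[\delta^{1/2},1]$, there is a filter admissible at scale $r$ in which the short collisions at scale $r$ have $(\nu\times\mu_i\times\mu_i)$-mass
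\[
\lessapprox\delta^{-2\eps}(r/\rho_i)^{s_1}r^\sigma.
\]
\end{prop}

\begin{proof}
For dyadic $\ell\in[\delta,2C_0]$, let $\lambda_{i,\ell}$ be the restriction of $\mu_i\times\mu_i$ to $\{\ell/2<|y-y'|\le\ell\}$, multiplied by $(\ell/\rho_i)^{-s_1}$. Lemma \ref{lem:trans} applies to a constant multiple of $\sum_iw_i\lambda_{i,\ell}$ and gives filters $\Gamma_{\ell,t}$. There are $O(m^2)$ dyadic pairs $(\ell,t)$ with $\delta^{1/2}\le t\lesssim1$. By Markov's inequality, outside a set of indices of weight $\lessapprox\delta^\eps$, all these pairs satisfy
\[
(\nu\times\lambda_{i,\ell})\big\{(x,y)\in\Gamma_{\ell,t},\ |\nabla N(z)\cdot e|\le t\big\}\le\delta^{-2\eps}t^\sigma.
\]

Consider a collision with $\ell/2<|y-y'|\le\ell$, where $r^2<\ell\le2C_0r$. By Taylor's theorem, $|\nabla N(z)\cdot e|\le t(\ell)$ for a dyadic $t(\ell)\sim r^2/\ell$, which we may take at least $r$. Use the filter $\bigcap_\ell\Gamma_{\ell,t(\ell)}$. Including the pairs with $|y-y'|\le r^2$, the short collisions have mass
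\[
\lessapprox(r^2/\rho_i)^{s_1}+\delta^{-2\eps}\sum_\ell(\ell/\rho_i)^{s_1}(r^2/\ell)^\sigma\lessapprox\delta^{-2\eps}(r/\rho_i)^{s_1}r^\sigma.\qedhere
\]
\end{proof}

\section{Counting collisions}\label{s:count}

\noindent Let $\mu'$ be a probability measure on $\spt\mu$. Masses of triples now refer to $\nu\times\mu'\times\mu'$. A \textit{trimming} restricts attention to $x\in X'$ and $y,y'\in Y'$, where the complements of $X'$ and $Y'$ have $\nu$- and $\mu'$-measure $\lessapprox\delta^\eta$, respectively.

The next lemma says that sampling is accurate as long as few collisions are short.

\begin{lem}\label{lem:variance}
Let $\Gamma$ be admissible at scale $r\le\delta^\eps$, and let $\theta\le1$. Suppose that, after a trimming, the collisions at scale $r$ have mass $\lessapprox p$ and the short ones have mass $\lessapprox\theta p$. Suppose also that $r^\beta\le\theta p^{1/2}$. Then after a further trimming,
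\[
MV\lessapprox\delta^{-\eta}\theta p^2
\]
whenever each $h_v$ is the indicator of a set of remaining collisions with $v(z)=v$.
\end{lem}

\begin{proof}
The \textit{degree} of a point $x$ or $y$ is the conditional probability of a collision given that point. By Markov's inequality, removing all points of degree above $p^*:=\delta^{-\eta}p$ is a trimming. Let $X',Y'$ be the remaining sets.

For $x\in X'$, restrict $\mu'$ to $\{y\in Y':(x,y)\in\Gamma\}$, and let $f_x$ be its image under $y\mapsto N(x-y)$. Let $f_{x,v}$ be the part coming from $v(x-y)=v$. Write $J_u:=[u-r^2,u+r^2]$ and $\langle f,g\rangle:=\int g(J_u)\,df(u)$. Partitioning $\R$ into intervals $I$ of length $r^2$ gives
\[
\sum_If(I)g(I)\le\langle f,g\rangle\le\sum_If(I)g(3I).
\]
Hence $\langle f,g\rangle^2\le9\langle f,f\rangle\langle g,g\rangle$. Since $\langle f_x,f_x\rangle\le p^*$, we also have $f_x(J_u)\le3\sqrt{p^*}$. Collisions with $v(z)=v(z')$ are short, so
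\begin{equation}\label{eq:diag}
\int_{X'}\sum_v\langle f_{x,v},f_{x,v}\rangle\,d\nu(x)\lessapprox\theta p.
\end{equation}
We estimate each term $Z_R:=\sum_v\E[\E(h_v\mid R)^2]$ in \eqref{eq:var}.

First, $\E(h_v\mid x)\le\langle f_{x,v},f_x\rangle$, so \eqref{eq:diag} gives $Z_{\{x\}}\lessapprox p^*\theta p$.

Next, the Cauchy--Schwarz inequality and the degree bound for $y'\in Y'$ give
\[
\E(h_v\mid y')^2\le p^*\int_{\{x\in X':(x,y')\in\Gamma\}}\frac{f_{x,v}(J_{N(z')})^2}{f_x(J_{N(z')})}\,d\nu(x),
\]
where $0/0:=0$. Integrate in $y'$. Since $f_x(J_u)\ge f_x(I)$ for $u\in I$,
\[
\int\frac{f_{x,v}(J_u)^2}{f_x(J_u)}\,df_x(u)\le\sum_If_{x,v}(3I)^2\le9\langle f_{x,v},f_{x,v}\rangle.
\]
Thus $Z_{\{y'\}}\lessapprox p^*\theta p$ as well.

For the other terms, use $Z_R\lessapprox p\,\sup_v\|\E(h_v\mid R)\|_\infty$. By (A2) and the bound on $f_x(J_u)$, this supremum is
\begin{itemize}
\item $\lessapprox r^\beta\sqrt{p^*}$ for $R=\{y\}$;
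\item $\lesssim\sqrt{p^*}$ for $R=\{x,y\}$ and $R=\{x,y'\}$;
\item $\lessapprox r^\beta$ for $R=\{y,y'\}$;
\item at most $1$ for $R=\{x,y,y'\}$.
\end{itemize}
As $M\sim r^{-\beta}$, we conclude that
\[
MV\lessapprox p^*\theta p+p\sqrt{p^*}\,r^\beta+pr^{2\beta}\lessapprox\delta^{-\eta}\theta p^2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:iterate}
Let $0<\tau\le1$, and let $\delta^{1/2}\le r_*\le r_0\le\delta^\eps$ with $r_*,r_0$ dyadic. Let $p(r)$ be a constant multiple of $r^{2\tau}$ with $\delta^{10}\le p(r)\le\delta^{-10}$ on $[r_*,r_0]$. Assume the following for all dyadic $r\in[r_*,r_0]$.
\begin{enumerate}
\item[(i)] In some filter admissible at scale $r$, the short collisions at scale $r$ have mass $\lessapprox\delta^{5\eta}p(r)$.
\item[(ii)] $r^\beta\le\delta^{5\eta}p(r)^{1/2}$.
\item[(iii)] In some filter admissible at scale $r_0$, the collisions at scale $r_0$ have mass $\lessapprox p(r_0)$.
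\end{enumerate}
Then, after a trimming, the collisions at scale $r_*$ have mass $\lessapprox p(r_*)$ in some filter admissible at scale $r_*$.
\end{prop}

\begin{proof}
Suppose the conclusion holds at scale $r$, and let $r_1\in[\delta^\eta r,r/2]$ be dyadic with $r_1\ge r_*$. Intersect the current filter with the one in (i), and trim as in Lemma \ref{lem:variance} with $\theta=\delta^{5\eta}$.

Run (T2) at scale $r$ with $t=r_1^2$, so that $q=r_1^2/r^2\ge\delta^{2\eta}$. By \eqref{eq:amp}, each wide collision at scale $r_1$ is a candidate, where width refers to scale $r$. Each candidate is in turn a collision at scale $r$. Therefore
\[
MV\lessapprox\delta^{4\eta}p(r)^2\le(qp(r))^2.
\]
After we add the caps from Lemma \ref{lem:prune} to the filter, these wide collisions have mass $\lessapprox qp(r)$. The other collisions at scale $r_1$ are short at scale $r$, so by (i) they obey the same bound. Finally, $qp(r)\le p(r_1)$ because $\tau\le1$. Starting from (iii), we reach $r_*$ in $O(1/\eta)$ steps.
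\end{proof}

\section{Proof of Theorem \ref{thm:main} -- The case $\hdim E\le1$}\label{s:low}

\noindent We may assume $\hdim E>0$. Let $0<s<\hdim E$ and take an $s$-Frostman measure on $E$. If it charges a line $L$, then $\hdim(E\cap L)\ge s$, and every $x\in E\cap L$ has $\hdim\Delta_x^*(E)\ge s$. Otherwise, choose
\[
0<\tau<\sigma<\beta<\beta'<s,
\]
put two restrictions $\nu,\mu$ in standard position, and apply Lemma \ref{lem:tubes}. Let $\eps>0$ be small.

We apply Proposition \ref{prop:iterate} with
\[
\mu'=\mu,\qquad p(r)=\delta^{-2\eps}r^{2\tau},\qquad r_0\in(\delta^\eps/2,\delta^\eps],\qquad r_*=\delta^{1/2}.
\]
Proposition \ref{prop:short}, with a single piece and $\rho_1=1$, bounds the short collisions by $\delta^{-2\eps}r^{s+\sigma}\le r^{2(\sigma-\tau)}p(r)$. This gives (i) for small $\eta$. Condition (ii) follows from $r^\beta\le r^{\beta-\tau}p(r)^{1/2}$, and (iii) holds because $p(r_0)\gtrsim1$.

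Return to the unrounded measures. Let $\Omega_m$ be the set of pairs whose rounding survives the resulting filter and trimming. By \eqref{eq:light} and (A3), the numbers $(\nu\times\mu)(G\setminus\Omega_m)$ are summable. So $\Omega:=G\cap\bigcap_{m\ge m_1}\Omega_m$ has positive measure for large $m_1$.

Let $f_x$ be the image of $\mathbf 1_\Omega(x,\cdot)\mu$ under $y\mapsto N(x-y)$. For $m\ge m_1$,
\[
\int(f_x\times f_x)\{|u-u'|\le\delta/2\}\,d\nu(x)\lessapprox\delta^{\tau-2\eps}.
\]
Summing over $m$ gives
\[
\iiint|u-u'|^{-\alpha}\,df_x(u)\,df_x(u')\,d\nu(x)<\infty\qquad(0<\alpha<\tau-2\eps).
\]
Hence, for some $x\in E$, the set $\Delta_x^*(E)$ carries a nonzero measure of finite $\alpha$-energy, and $\hdim\Delta_x^*(E)\ge\alpha$. Since $\alpha$ can be arbitrarily close to $\hdim E$, part (a) follows. \qed

\section{Proof of Theorem \ref{thm:main} -- The case $\hdim E>1$}\label{s:high}

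\noindent Let $1<s<2$ and $s_1:=(1+s)/2$. Choose $b>0$ so small that
\[
s_1\ge1+10b,\qquad\frac{2b(d+1)}{s-s_1}<\frac1{200},
\]
and put
\[
\sigma:=1-2b,\quad\beta:=1-b,\quad\beta':=1-\tfrac b2,\quad\eps:=\tfrac b{400},\quad c:=\tfrac b{20}.
\]
Write $\mu^x$ for the image of a measure $\mu$ under $y\mapsto N(x-y)$.

\begin{prop}\label{prop:band}
Let $\nu,\mu$ be as in the conclusion of Lemma \ref{lem:tubes}, with these parameters. There is $\gamma>0$ such that, for all large $m$,
\[
\int\|\mu^x*k_\delta\|_1\,d\nu(x)\le\delta^\gamma.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:pieces} with $\varrho\in(\delta^{2b}/2,\delta^{2b}]$. For large $m$ the pieces have $\delta^{1/200}\le\rho_i\le\delta^{2b}$. Round all the measures to $\Lambda$, which changes the integral by $O(\delta^2)$.

Since $\|k_\delta\|_1\le2$, we may discard any part of $\nu\times\mu$ whose mass is at most a fixed positive power of $\delta$. Discard the remainder in Lemma \ref{lem:pieces} and the exceptional pieces in Proposition \ref{prop:short}. Fix a remaining piece $\mu'=\mu_i$ and write $\rho=\rho_i$.

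\smallskip
\emph{Step 1: an upper bound for collisions.} Put
\[
p(r):=\delta^{-4\eps}\rho^{\sigma-2}r^2,
\]
and let $r_0\in(\rho\delta^\eps/2,\rho\delta^\eps]$ be dyadic. For $r\le\rho$, Proposition \ref{prop:short} bounds the short collisions by
\begin{equation}\label{eq:shortII}
\delta^{-2\eps}(r/\rho)^{s_1}r^\sigma=\delta^{2\eps}(r/\rho)^{s_1+\sigma-2}p(r)\le\delta^{2\eps}(r/\rho)^{8b}p(r).
\end{equation}
The localization provides the room needed in (ii):
\begin{equation}\label{eq:room}
r^\beta p(r)^{-1/2}\le r^{-b}\rho^{1/2}\le\delta^{b/2}.
\end{equation}
Every collision at scale $r_0$ is a short collision at scale $\rho$. In a suitable filter these have mass $\lessapprox\delta^{-2\eps}\rho^\sigma\sim p(r_0)$. Thus Proposition \ref{prop:iterate} applies with $\tau=1$.

Stop at the dyadic scale $r$ with $\delta^{1-c}\le r^2<4\delta^{1-c}$, and write $p=p(r)$. Then $r/\rho\le\delta^{1/3}$. By \eqref{eq:shortII} and \eqref{eq:room}, after intersecting filters we may apply Lemma \ref{lem:variance} with $\theta=\delta^{b/2}$. We obtain a filter $\Gamma$, admissible at scale $r$, and a trimming $X',Y'$ for which the collisions have mass $\lessapprox p$, the short collisions have mass $\lessapprox\delta^{b/2}p$, and
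\begin{equation}\label{eq:MV}
MV\lessapprox\delta^{4c}p^2.
\end{equation}
Here \eqref{eq:MV} holds for every family $(h_v)$ allowed in that lemma.

\smallskip
\emph{Step 2: removing overloaded caps.} Let $h_v$ indicate the remaining candidates with $v(z)=v$, so that $\sum_va_v\lessapprox p$. We must remove the directions with large $a_v$. Listing them would cost too much in the union bound, so we let a sample name them.

By Markov's inequality, there is a sample $W_0$ whose averages $U_v^0$ satisfy
\[
\sum_vU_v^0\lessapprox p,\qquad\sum_v(U_v^0-a_v)^2\le3V.
\]
Choose $T\sim\delta^{4c}p/M$ with $M^3T$ a power of two, and put $B:=\{v:U_v^0>T\}$. Then $|B|\lessapprox\delta^{-4c}M$. If $v\notin B$, either $a_v\le2T$ or $a_v\le2|U_v^0-a_v|$. Therefore
\begin{equation}\label{eq:loads}
M\sum_{v\notin B}a_v^2\lessapprox MTp+MV\lessapprox\delta^{4c}p^2.
\end{equation}
For each $y$, the points $x$ with $(x,y)$ light and $v(x-y)\in B$ have measure at most
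\begin{equation}\label{eq:Bmass}
|B|r^{\beta'}\lessapprox\delta^{-b/5}r^{b/2}\lesssim\delta^{b/25}.
\end{equation}

\smallskip
\emph{Step 3: cancellation.} Keep $W_0$ fixed, and run (T3) with threshold $M^3T$ on a new random sample $W$. The test has size $\lessapprox M$, and $\E|I|\lessapprox M^3p$. The conditions defining its indices are symmetric in $y$ and $y'$. Hence \eqref{eq:MV} and \eqref{eq:loads} give
\[
M\,\E\sum_v(L_v/M^3)^2\lessapprox\delta^{4c}p^2.
\]
Taking expectations in \eqref{eq:cancel} and using $\delta/r^2\le\delta^c$, we find that
\begin{equation}\label{eq:mean}
M^{-3}\Big|\E\sum_iF_i\Big|\lessapprox\delta^{2c}p.
\end{equation}

For $x\in X'$, restrict $\mu'$ to $\{y\in Y':(x,y)\in\Gamma,\ v(x-y)\notin B\}$, and let $f_x$ be its image under $y\mapsto N(x-y)$. Apply \eqref{eq:K} to $f_x$ and integrate over $X'$. Since $8\delta\le r^2/4$, every wide triple that contributes is a candidate. So the wide triples contribute exactly $M^{-3}\E\sum F_i$. The other contributing triples are short collisions. By \eqref{eq:mean},
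\[
\delta\int_{X'}\|f_x*k_\delta\|_2^2\,d\nu(x)\lessapprox\delta^{2c}p.
\]
The function $f_x*k_\delta$ is supported on an interval of length $O(\rho)$, so
\[
\Big(\int_{X'}\|f_x*k_\delta\|_1\,d\nu(x)\Big)^2\lessapprox\rho\,\delta^{2c-1}p\lesssim\delta^{c-4\eps}\rho^{-2b}\le\delta^{3b/100}.
\]

Take square roots and sum over the pieces with weights $w_i$. The pairs left out are controlled by \eqref{eq:light}, in which $G$ is now the whole space, by (A3), by \eqref{eq:Bmass}, and by the definition of a trimming. Their total mass is at most a fixed positive power of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Choose a compact set $Y\subseteq E$ with $\hdim Y>1$, and let $Z$ be the set of $x$ for which $\Delta_x^*(Y)$ is null. The length of $\Delta_x^*(Y)$ is upper semicontinuous in $x$, so $Z$ is Borel. It suffices to show that $\hdim Z\le1$.

If not, then for some $s\in(1,2)$ there are $s$-Frostman measures $\nu$ on $Z$ and $\mu$ on $Y$. They vanish on lines. Put them in standard position, and apply Lemma \ref{lem:tubes} and Proposition \ref{prop:band}. For $\nu$-almost every $x$,
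\[
\sum_m\|\mu^x*\chi_{4^{-m}}-\mu^x*\chi_{4^{1-m}}\|_1<\infty.
\]
So $\mu^x*\chi_{4^{-m}}$ converges in $L^1$, and $\mu^x$ is absolutely continuous. But $\mu^x$ is a probability measure carried by the null set $\Delta_x^*(Y)$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:interval}}\label{s:interval}

\noindent No filters are needed here. Take $s>4$ and $s$-Frostman measures $\nu,\mu$ on $E$ in standard position. Put
\[
H_m:=1+\max_{0\le j\le m}\int\|\mu^x*\chi_{4^{-j}}\|_\infty\,d\nu(x).
\]
Choose $c>0$ with $(1-c)(\frac12+\frac s8)\ge1+c$, and a dyadic $r$ with $\delta^{1-c}\le r^2<4\delta^{1-c}$.

Round the measures to $\Lambda$, which changes $\mu^x*k_\delta$ by $O(\delta)$ uniformly. To each rounded point $x$, attach a number $u\in\delta^3\Z$ and a sign such that
\[
\pm(\mu^x*k_\delta)(u)\ge\|\mu^x*k_\delta\|_\infty-O(\delta).
\]
Run (T4) at scale $r$ on samples of length $M:=\lceil r^{-s/2}\rceil$. Let $h_v$ indicate the indices with $v(z)=v$. An index has $|N(z)-u|\le r^2$, so
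\[
p:=\sum_va_v\lesssim r^2H_{m-1}.
\]
Given $x$ and $v$, the relevant points $y$ lie in a ball of radius $O(r)$. Given $y$ and $v$, the relevant points $x$ lie in a tube of width $O(r)$. Thus $\E(h_v\mid x)$ and $a_v$ are $O(r^s)$, while $\E(h_v\mid y)=O(r^{s-1})$. By \eqref{eq:var},
\[
M\,\E\sum_vU_v^2\lesssim p\big(Mr^s+r^{s-1}+M^{-1}\big)\lesssim pr^{s/2}.
\]
Taking expectations in \eqref{eq:cancel} gives, for the unrounded measures as well,
\begin{equation}\label{eq:sup}
\int\|\mu^x*k_\delta\|_\infty\,d\nu(x)\lessapprox\delta+\frac1\delta\Big[\Big(\frac\delta{r^2}\Big)^2p+(pr^{s/2})^{1/2}\Big]\lesssim\delta^cH_{m-1}.
\end{equation}
Hence $H_m\le(1+4^{-cm/2})H_{m-1}$ for large $m$. So $H_m$ is bounded and \eqref{eq:sup} is summable. For $\nu$-almost every $x$, the functions $\mu^x*\chi_{4^{-m}}$ therefore converge uniformly to a continuous density for $\mu^x$. This density is positive on some interval, which lies in $\Delta_x^*(\spt\mu)\subseteq\Delta_x^*(E)$. \qed

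\medskip
We do not know whether the constant $4$ in Theorem \ref{thm:interval} can be lowered. Our results also leave the Euclidean pinned conjecture open. The proof uses independent perturbations of size nearly $r^2$ on caps of radius $r$, and we do not know whether any $C^\infty$ norm satisfies Theorem \ref{thm:main}.

\end{document}
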